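\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,natbib,enumerate}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{Assumption}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\begin{document}

\title{Optimal Uniform Convergence Rates under Weak Dependence:\\ A Comparison Theorem for $\beta$-Mixing Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study uniform convergence when the data are stationary and $\beta$-mixing. We first prove a comparison theorem: the sum of any centered function of the data is dominated, in the convex order, by a constant multiple of an explicit sum of independent terms. There is no coupling error and no condition on the dimension, the norm or the function class. Moment, maximal and exponential inequalities for independent sums therefore apply to $\beta$-mixing data. We then use the theorem to find the minimax sup-norm rates for nonparametric instrumental variables (NPIV) regression and for nonparametric regression with serially correlated errors. These rates are slower than the i.i.d.\ rates, by a power of $n$ under algebraic mixing and by a power of $\log n$ under geometric mixing, and sieve estimators attain them. The theorem also gives a Bernstein inequality for dependent random matrices with the optimal logarithmic factor, a Talagrand inequality for geometrically mixing sequences, and a functional central limit theorem for every bounded uniform Donsker class.
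\end{abstract}

\section{Introduction}

Many relations in macroeconomics and finance take the form
\begin{equation}\label{model}
Y_{1i}=h_0(Y_{2i})+\epsilon_i,\qquad E[\epsilon_i|X_i]=0,
\end{equation}
where $h_0$ is unknown, $Y_{2i}$ may be endogenous, $X_i$ is a vector of instruments and $i$ indexes time. This is the NPIV model of \cite{NP}. It is ordinary regression when $Y_{2i}=X_i$. The observations $Z_i=(X_i,Y_{1i},Y_{2i})$ are serially dependent, and the errors are often serially correlated, as when $Y_{1i}$ is a multi-period return. We ask what such dependence costs when error is measured uniformly, both in this model and for empirical processes in general.

The i.i.d.\ case is well understood. \cite{HH} and \cite{CR} obtain the optimal $L^2$ rates. \cite{CC13,CC18} show that the sieve estimator attains the optimal sup-norm rate $(n/\log n)^{-p/(2(p+\varsigma)+d)}$, where $p$ is the smoothness of $h_0$, $d$ is the dimension of $Y_2$ and $\varsigma$ is the degree of ill-posedness. \cite{CCK} make this estimator adaptive. With dependent data, \cite{CC13,CC15} recover the regression rate of \cite{Stone} when the errors are martingale differences. \cite{Masry} and \cite{Hansen} do so for kernel estimators under bounds on the joint densities of $(X_0,X_t)$. We know of no minimax sup-norm rate for either model under a mixing condition alone.

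The obstacle is not specific to (\ref{model}). The standard tool for $\beta$-mixing data replaces the sample by independent blocks of length $q$, outside an event of probability $n\beta(q)/q$ \citep{Berbee,Yu}. The block length must grow with $n$, and the resulting bounds typically lose a power of $q$. Sharper results exist, but each relies on a particular structure. Examples are bracketing entropy \citep{DMR95,DM}, universal entropy \citep{AY,Rio}, real-valued sums \citep{MPR}, matrix-valued sums \citep{BMY} and the Markov property \citep{Adamczak}.

Our main result (Theorem \ref{main}) needs no such structure. For every centered vector-valued $f$ and every convex $\Phi$,
\begin{equation}\label{intro}
E\,\Phi\Big(\sum_{i=1}^n f(Z_i)\Big)\le E\,\Phi\Big(C\sum_{k\ge0}2^k\sum_{j\le n/2^k} r_{kj}\,\eta_{kj}\,f(Z_{kj})\Big).
\end{equation}
The terms on the right are independent. Each $Z_{kj}$ has the marginal law of the data, $r_{kj}$ is a random sign, and $\eta_{kj}\in\{0,1\}$. For $k\ge1$, the probability that $\eta_{kj}=1$ is at most the mixing coefficient at a lag somewhat smaller than $2^k$. In words, a $\beta$-mixing sample is no worse than an independent sample in which a few observations are repeated many times. The theorem has four main consequences.
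\begin{enumerate}[(1)]
\item The minimax sup-norm rate in (\ref{model}) is $n^{-p/(2(p+\varsigma)+d+d/\gamma)}$ when $\beta(t)\lesssim t^{-\gamma}$ with $\gamma>1$. It is $(n/\log^2n)^{-p/(2(p+\varsigma)+d)}$ under geometric mixing. The assumptions are stated in Section \ref{npiv}.
\item For stationary geometrically mixing matrices, Bernstein's inequality holds with $\log n$ in place of the factor $\log^2n$ of \cite{BMY}. The factor $\log n$ cannot be reduced.
\item Talagrand's inequality holds at all deviation levels for all geometrically $\beta$-mixing sequences. Earlier versions cover Markov chains \citep{Adamczak} and uniformly mixing sequences \citep{Samson}.
\item Every bounded uniform Donsker class satisfies the functional central limit theorem when $\sum_t\sqrt{\beta(t)/t}<\infty$. No entropy condition is needed.
\end{enumerate}

Convex comparisons with independent sums are classical for sampling without replacement \citep{Hoeffding} and for negatively associated variables \citep{Shao}. We are not aware of one for mixing sequences. Our proof uses the Cantor-like index sets of \cite{MPR} and \cite{BMY}. The laws of the $\eta_{kj}$ are analogues of the weight functions in the variance inequality of \cite{Viennet}. The new step is Lemma \ref{key}, which converts a small perturbation in total variation into the addition of a rare \emph{independent} summand. Unlike a coupling, this step can be repeated at every scale without leaving a remainder. The sequences in our lower bounds are in the spirit of the examples of \cite{DMR94}.

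Section \ref{comp} states the comparison theorem. Section \ref{npiv} gives upper and lower bounds for NPIV estimation, and Section \ref{ls} treats least squares (LS) regression. Section \ref{useful} contains the results on random matrices and empirical processes. Proofs are in the appendix.

\paragraph{Notation:} $\|\cdot\|$ is the Euclidean norm of a vector and the spectral norm of a matrix, and $\|\cdot\|_F$ is the Frobenius norm. We write $|x|_\infty=\max_j|x_j|$, and $\|h\|_\infty$ for the sup norm of a function. $M^+$ is the Moore--Penrose inverse and $\mathbb E_n$ is the sample average. $B(p,L)$ is the ball of radius $L$ in the H\"older--Zygmund space $B^p_{\infty,\infty}([0,1]^d)$. We write $a\lesssim b$ if $a\le Cb$ for a constant depending only on the constants in the assumptions, and $a\asymp b$ if also $b\lesssim a$. For integrable random vectors in $\mathbb R^N$, the \emph{convex order} $U\preceq V$ means that $E\Phi(U)\le E\Phi(V)$ for all convex $\Phi:\mathbb R^N\to\mathbb R$.

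\section{A comparison theorem for weakly dependent data}\label{comp}

\subsection{The independent sum}

Let $\{Z_i\}_{i=-\infty}^\infty$ be strictly stationary, with values in a Borel space $\mathcal Z$ and marginal law $P$. For $t\ge1$, let $\beta(t)$ be the total variation distance between the joint law of $(Z_i)_{i\le0}$ and $(Z_i)_{i\ge t}$ and the product of their laws. Write $V_n(f)=\sum_{i=1}^nf(Z_i)$ and $m=\lfloor\log_2n\rfloor$.

Given measurable functions $w_0,\dots,w_m:\mathcal Z\to[0,1]$, let $(Z_{kj},\eta_{kj},r_{kj})$ be independent triples indexed by $0\le k\le m$ and $1\le j\le 2^{m-k}$. Here $Z_{kj}\sim P$, the variable $\eta_{kj}\in\{0,1\}$ satisfies $\mathbb P(\eta_{kj}=1|Z_{kj})=w_k(Z_{kj})$, and $r_{kj}$ is an independent symmetric sign. Define
\begin{equation}
U_k(f)=\sum_{j=1}^{2^{m-k}}r_{kj}\eta_{kj}f(Z_{kj}),\qquad V_n^*(f)=\sum_{k=0}^m2^kU_k(f).
\end{equation}
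We call $U_k$ the $k$th \emph{layer}. Each layer is a thinned and symmetrized i.i.d.\ sum, and the layers are independent.

\subsection{A general upper bound in the convex order}

\begin{theorem}\label{main}
Let $n\ge1$, let $g_1,\dots,g_m$ be any positive integers, and put
\begin{equation*}
C_g=2\Big(2+\sum_{k=1}^m\frac{g_k}{2^k}\Big)\prod_{k=1}^m\big(1+\beta(g_k)\big).
\end{equation*}
There are functions $w_0\equiv1$ and $w_1,\dots,w_m$ with $E[w_k(Z_1)]\le\beta(g_k)$ for $k\geq 1$ such that
\begin{equation*}
V_n(f)\preceq C_g\,V_n^*(f)
\end{equation*}
for every $N$ and every integrable $f:\mathcal Z\to\mathbb R^N$ with $E[f(Z_1)]=0$.
\end{theorem}

The gaps $g_k$ are free parameters. The choice $g_k=\lceil2^k/k^2\rceil$ keeps $C_g$ bounded in $n$ whenever $\beta(t)\lesssim t^{-\gamma}$ for some $\gamma>0$. In applications one scale $2^{k^*}$ usually dominates, and taking $g_k\asymp2^k$ near $k^*$ avoids any logarithmic loss. If $\beta(t)$ stays close to one over a long initial range, one can apply the theorem to blocks of observations.

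\begin{remark}\label{classes}
The functions $w_k$ do not depend on $f$. Let $\mathcal F$ be a countable class of centered real functions and write $\|V\|_{\mathcal F}=\sup_{f\in\mathcal F}|V(f)|$. Monotone convergence over finite subclasses gives
\begin{equation*}
E\,\varphi(\|V_n\|_{\mathcal F})\le E\,\varphi(C_g\|V_n^*\|_{\mathcal F})
\end{equation*}
for every increasing convex $\varphi$ on $[0,\infty)$. The same holds for functions with values in a separable Banach space.
\end{remark}

\begin{remark}
The layers correspond to behavior that mixing does permit. For any set of probability $\omega\le1/2$ and any $q$, Lemma \ref{sticky} gives a sequence with marginal $P$ and $\beta(t)\le2\omega\,1\{t<q\}$ in which draws from that set are repeated $q$ times, unless another such draw intervenes. We do not know whether one can take $g_k=2^k$ for all $k$ and keep the constant bounded in $n$.
\end{remark}

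\section{Optimal uniform convergence rates for sieve NPIV estimators}\label{npiv}

\subsection{Upper bounds on uniform convergence rates}

Let $Y_2\in[0,1]^d$ and $h_0\in B(p,L)$. Let $\psi^J(Y_2)$ and $b^K(X)$ be vectors of $J$ and $K$ basis functions, and define
\begin{equation*}
S=E[\psi^Jb^{K\prime}],\qquad G=E[b^Kb^{K\prime}],\qquad A=(SG^{-1}S')^{-1}SG^{-1}.
\end{equation*}
Let $\widehat S,\widehat G,\widehat A$ be the sample versions, with generalized inverses where needed. The sieve NPIV estimator \citep{NP,BCK} and its population counterpart are
\begin{equation*}
\widehat h=\psi^{J\prime}\widehat A\,\mathbb E_n[b^K(X)Y_1],\qquad Q_Jh=\psi^{J\prime}A\,E[b^K(X)h(Y_2)].
\end{equation*}
Let $\sigma_{JK}$ be the $J$th singular value of $S$, and let $Th=E[h(Y_2)|X=\cdot\,]$.

\begin{assumption}\label{mix}
$\{Z_i\}$ is strictly stationary and $\beta(t)\le\bar\beta(t)$ for all $t\ge1$, where either (a) $\bar\beta(t)=c_0t^{-\gamma}$ with $\gamma>1$, or (b) $\bar\beta(t)=c_0e^{-\gamma t}$ with $\gamma>0$.
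\end{assumption}

The cost of dependence will be measured by the function
\begin{equation}\label{theta}
\Theta(D)=\begin{cases}D^{1/\gamma}&\text{in case (a)},\\ \log^2(eD)&\text{in case (b)}.\end{cases}
\end{equation}

\begin{assumption}\label{err}
$E[\epsilon_i|X_i]=0$ and $|\epsilon_i|\le\bar\sigma$, for a constant $\bar\sigma\ge2$.
\end{assumption}

\begin{assumption}\label{sieve}
(i) $J\le K\lesssim J$. (ii) The eigenvalues of $G$ and $E[\psi^J\psi^{J\prime}]$ are bounded away from zero and infinity. (iii) $\sup_x\|b^K(x)\|\lesssim\sqrt K$ and $\sup_y\sum_{j}|\psi^J_j(y)|\lesssim\sqrt J$.
\end{assumption}

\begin{assumption}\label{bias}
$\sigma_{JK}>0$ and, uniformly over $h\in B(p,L)$,
\begin{equation*}
\|h-Q_Jh\|_\infty+\sigma_{JK}^{-1}\big\|E[b^K(X)(h-Q_Jh)(Y_2)]\big\|\lesssim J^{-p/d}.
\end{equation*}
\end{assumption}

Assumption \ref{err} allows serial correlation. Assumption \ref{sieve} holds for normalized B-splines, wavelets and piecewise polynomials when the marginal densities are bounded away from zero and infinity. Assumption \ref{bias} is the bias bound delivered by the stability conditions of \citet[Assumption 4]{CC18}. The last two assumptions involve only the marginal law of $(X,Y_2)$, so they ask for nothing beyond the i.i.d.\ theory.

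\begin{theorem}\label{upper}
Let Assumptions \ref{mix}--\ref{bias} hold. If $J\to\infty$ and $\sigma_{JK}^{-1}K\sqrt{\Theta(K)/n}\lesssim1$, then, uniformly over these models,
\begin{equation*}
\|\widehat h-h_0\|_\infty=O_p\Big(J^{-p/d}+\sigma_{JK}^{-1}\sqrt{K\Theta(K)/n}\Big).
\end{equation*}
(1) Mildly ill-posed case ($\sigma_{JK}^{-1}\lesssim J^{\varsigma/d}$ with $\varsigma\ge0$). If $p\ge d/2$ and $J\asymp\delta_n^{-d/p}$, the rate is
\begin{equation}\label{rate}
\delta_n=\begin{cases}n^{-p/(2(p+\varsigma)+d+d/\gamma)}&\text{in case (a)},\\ (n/\log^2n)^{-p/(2(p+\varsigma)+d)}&\text{in case (b)}.\end{cases}
\end{equation}
(2) Severely ill-posed case ($\sigma_{JK}^{-1}\lesssim\exp(\frac12J^{\varsigma/d})$ with $\varsigma>0$). If $J\asymp(\log n)^{d/\varsigma}$ and $J^{\varsigma/d}\le\frac12\log n$, the rate is $(\log n)^{-p/\varsigma}$, as for i.i.d.\ data.

\smallskip\noindent(3) Heavy tails. In case (b), the bound on $|\epsilon_i|$ may be replaced by $E[\epsilon_i^2|X_i]\lesssim1$ and $E|\epsilon_i|^{2+\delta}\lesssim1$, provided $\log K\asymp\log n$ and $K\log^2n\lesssim n^{\delta/(2+\delta)}$.
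\end{theorem}

The general bound has the form of the i.i.d.\ bound in \citet[Theorem 3.1]{CC13}, with $\Theta(K)$ in the place of $\log n$. We next show that this change is unavoidable.

\subsection{Lower bounds on uniform convergence rates}

We use a local form of the link condition.

\begin{assumption}\label{link}
$X$ has a density on $[0,1]^d$ that is bounded away from zero and infinity. For every dyadic cube $\Omega$ of side $2^{-j}$ there is $h_\Omega\in B(p,L)$ such that $h_\Omega$ and $Th_\Omega$ vanish outside $\Omega$, $\|h_\Omega\|_\infty\gtrsim2^{-jp}$ and $\|Th_\Omega\|_\infty\lesssim2^{-j(p+\varsigma)}$.
\end{assumption}

\begin{theorem}\label{lower}
Fix a law $F$ of $(X,Y_2)$ satisfying Assumption \ref{link}. Let $\mathcal P$ be the set of processes satisfying (\ref{model}) and Assumptions \ref{mix} and \ref{err}, with $(X_i,Y_{2i})\sim F$ and $h_0\in B(p,L)$. There is $c>0$ such that, with $\delta_n$ as in (\ref{rate}),
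\begin{equation*}
\liminf_{n\to\infty}\ \inf_{\widetilde h_n}\ \sup_{\mathcal P}\ \mathbb P\big(\|\widetilde h_n-h_0\|_\infty\ge c\,\delta_n\big)\ge\tfrac14 .
\end{equation*}
The infimum is over all estimators, including those that know $F$.
\end{theorem}

The assumptions of the two theorems are compatible at every degree of ill-posedness.

\begin{lemma}\label{design}
For every $\varsigma>0$ and $p>0$ there are a law $F$ and sieves for which Assumptions \ref{sieve}, \ref{bias} and \ref{link} hold and $\sigma_{JK}^{-1}\lesssim J^{\varsigma/d}$.
\end{lemma}

Hence, for $p\ge d/2$, $\delta_n$ is the minimax rate over the mildly ill-posed models of Theorem \ref{upper}(1). It is also the minimax rate at each fixed design that satisfies Assumption \ref{link} in addition.

\section{Optimal uniform convergence rates for sieve LS estimators}\label{ls}

When $Y_2=X$, the restriction $p\ge d/2$ can be dropped.

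\begin{corollary}\label{lscor}
Let $Y_2=X$ have a density on $[0,1]^d$ that is bounded away from zero and infinity, and let Assumptions \ref{mix} and \ref{err} hold. For every $p>0$, the minimax sup-norm rate over $B(p,L)$ is $\delta_n$ in (\ref{rate}) with $\varsigma=0$. It is attained by LS on piecewise polynomials of degree $\lfloor p\rfloor$ over a partition into $\asymp\delta_n^{-d/p}$ equal dyadic cubes.
\end{corollary}

Stone's rate is therefore not attainable under mixing alone, even when the mixing is geometric. The least favorable processes repeat observations, which the martingale condition of \cite{CC13,CC15} and the density conditions of \cite{Masry} and \cite{Hansen} exclude. Corollary \ref{lscor} shows that those conditions cannot simply be removed.

\begin{remark}
Our results also help when the errors are martingale differences. To obtain Stone's rate, \citet[Theorem 4.1]{CC13} need $\|\widehat G-G\|=O_p(\sqrt{(\log n)/K})$ at $K\asymp(n/\log n)^{d/(2p+d)}$. Under algebraic mixing they verify this when $(2+\gamma)d<2\gamma p$. Theorem \ref{matrix} gives $\|\widehat G-G\|=O_p(\sqrt{K^{1+1/\gamma}/n})$ when $K^{1+1/\gamma}\lesssim n$, so $(1+\gamma)d\le2\gamma p$ suffices.
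\end{remark}

\section{Useful results on random matrices and empirical processes}\label{useful}

\subsection{Sums of dependent random matrices}

The first result does not involve the dimensions of the matrices.

\begin{theorem}\label{matrix}
Let Assumption \ref{mix} hold. Let $f$ be matrix-valued with $E[f(Z_1)]=0$. Suppose that, for some $R,v>0$ and $D\ge1$,
\begin{equation*}
\|f\|\le R,\qquad\max\{\|E[ff']\|,\|E[f'f]\|\}\le v^2,\qquad\|f\|_F^2\le Dv^2 .
\end{equation*}
Then $E\|V_n(f)\|\le C\big(v\sqrt{n\Theta(D)}+R\,\Theta(D)\big)$, where $C$ depends only on $c_0$ and $\gamma$.
\end{theorem}

For a sieve Gram matrix under algebraic mixing, this replaces the factor $n^{1/(1+\gamma)}\log K$ that comes from blocking \citep[Lemma 5.3]{CC13} by $K^{1/\gamma}$.

Under geometric mixing, blocks of length $\log n$ can be treated as independent at every deviation level, with no additive term $n\beta(q)/q$.

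\begin{theorem}\label{bern}
Suppose $\beta(t)\le e^{-(t-1)/t_0}$ for all $t\ge1$. Let $n\ge2$ and $q=\lceil2t_0\log n\rceil$. Let $U=\sum_{j\le n/q}r_jB_j$, where the $B_j$ are independent copies of $V_q$ and the $r_j$ are independent signs.

\smallskip\noindent(1) Let $|\cdot|$ be any seminorm on $\mathbb R^N$, and let $f$ be centered with $|f|\le R$. For $0\le\theta\le1/(qR)$,
\begin{equation*}
E\exp\big(\theta|V_n(f)|/12\big)\le3\,E\exp\big(\theta|U(f)|\big).
\end{equation*}
(2) Let $f$ be a centered $d_1\times d_2$ matrix with $\|f\|\le R$. Put $v_q^2=q^{-1}\max\{\|E[V_qV_q']\|,\|E[V_q'V_q]\|\}$. For all $x>0$,
\begin{equation*}
\mathbb P\big(\|V_n(f)\|\ge12x\big)\le3(d_1+d_2)\exp\Big(\frac{-x^2}{3nv_q^2+2qRx}\Big).
\end{equation*}
(3) Let $\mathcal F$ be a countable class of centered real functions bounded by $R$. Put $v_q^2=q^{-1}\sup_{f\in\mathcal F}E[V_q(f)^2]$. For all $x>0$,
\begin{equation*}
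\mathbb P\big(\|V_n\|_{\mathcal F}\ge30\,E\|U\|_{\mathcal F}+12x\big)\le3\exp\Big(\frac{-x^2}{3nv_q^2+2qRx}\Big).
\end{equation*}
\end{theorem}

\cite{BMY} prove an inequality like (2), without stationarity, in which the coefficient of $Rx$ has order $\log^2n$. The scalar inequality with a variance term in \cite{MPR}, which needs only strong mixing, has the same order.

\begin{remark}
The coefficient of $Rx$ cannot be $o(\log n)$, even for scalars. This is known from Markov chain examples \citep{Adamczak} and can be seen directly. Apply Lemma \ref{sticky} with repetition length $q_0=\lfloor\frac12\log n\rfloor$ and $\alpha=1/n$. Let $f$ be a symmetric sign on $\mathcal E$ and zero elsewhere. For large $n$ the mixing condition holds with $t_0=1$, and $nv_q^2\le2q_0^2$. The ratio $V_n(f)/q_0$ converges in law to a sum of Poisson(1) many random signs. A coefficient $o(\log n)$ would make this limit sub-Gaussian, which it is not.
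\end{remark}

\subsection{Empirical processes over general classes}

For a countable class $\mathcal F$ of real functions, define
\begin{equation*}
\mathcal G(\mathcal F)=\sup\ E\sup_{f\in\mathcal F}\Big|\sum_ja_j\xi_jf(z_j)\Big|.
\end{equation*}
The $\xi_j$ are independent standard normal, and the outer supremum is over finitely many points $z_j\in\mathcal Z$ and weights with $\sum_ja_j^2\le1$. A class is \emph{uniform Donsker} if the i.i.d.\ functional central limit theorem holds uniformly over all laws. By \cite{GZ}, every uniformly bounded class of this kind has $\mathcal G(\mathcal F)<\infty$.

\begin{theorem}\label{donsker}
Let $\Sigma=\sum_{t\ge1}\sqrt{\beta(t)/t}<\infty$ and $\mathcal G(\mathcal F)<\infty$. Write $\nu_n(f)=n^{-1/2}V_n(f-Pf)$.

\smallskip\noindent(1) For all $n$, $E\|\nu_n\|_{\mathcal F}\le C\,\mathcal G(\mathcal F)$, where $C$ depends only on $\Sigma$.

\smallskip\noindent(2) If $\mathcal F$ is Donsker for i.i.d.\ sampling from $P$, then $\nu_n$ converges weakly in $\ell^\infty(\mathcal F)$ to a tight Gaussian process with covariance $\sum_{t\in\mathbb Z}\mathrm{Cov}(f(Z_0),g(Z_t))$.
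\end{theorem}

The condition $\Sigma<\infty$ holds if $\beta(t)\lesssim t^{-1}(\log t)^{-a}$ with $a>2$. At most the logarithm can be improved, since summability of the coefficients is essentially necessary for a single bounded function \citep{DMR94}. \cite{Rio} needs only summability but assumes a universal entropy bound, so neither result contains the other.

\appendix

\section{Proofs of main results}

The proofs for Section \ref{useful} do not use Sections \ref{npiv} or \ref{ls}.

\subsection{Proofs for Section \ref{comp}}

Call a convex $\Phi$ \emph{normalized} if $\Phi\ge0=\Phi(0)$. Subtracting a supporting affine function at $0$ shows that, for centered vectors, it suffices to check $U\preceq V$ on normalized $\Phi$. Such $\Phi$ satisfy
\begin{equation}\label{homog}
\Phi(cx)\le\Phi(x)\quad(0\le c\le1),\qquad a\Phi(x)\le\Phi(ax)\quad(a\ge1).
\end{equation}
The order $\preceq$ is transitive, and it is preserved by scaling and by independent sums. For centered $U$ we have $U\preceq aU$ when $a\ge1$, and $U\preceq U+U'$ when $U'$ is centered and independent of $U$.

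\begin{lemma}\label{key}
Let $U$ and $V$ be centered. Let $\nu$ be a measure on $\mathbb R^N$ with mass $\kappa\le1$ and finite first moment. Suppose that
\begin{equation*}
E\Phi(V)\le E\Phi(U)+\int\Phi\,d\nu\qquad\text{for all normalized }\Phi.
\end{equation*}
Let $\xi$ have law $\nu+(1-\kappa)\delta_0$, let $r$ be a symmetric sign, and let $U,\xi,r$ be independent. Then $V\preceq(1+\kappa)(U+2r\xi)$.
\end{lemma}

\begin{proof}
Let $\Phi$ be normalized. Jensen's inequality and (\ref{homog}) give $E\Phi(U+2x)\ge\Phi(2x)\ge2\Phi(x)$. Also $E\Phi(U-2x)\ge0$. Hence
\begin{align*}
E\Phi(U+2r\xi)&=(1-\kappa)E\Phi(U)+\frac12\int\big\{E\Phi(U+2x)+E\Phi(U-2x)\big\}\,d\nu(x)\\
&\ge(1-\kappa)E\Phi(U)+\int\Phi\,d\nu .
\end{align*}
Moreover $E\Phi(U)\le E\Phi(U+2r\xi)$. Adding $\kappa$ times this inequality to the previous one, and using (\ref{homog}) again,
\begin{equation*}
E\Phi(V)\le(1+\kappa)E\Phi(U+2r\xi)\le E\Phi\big((1+\kappa)(U+2r\xi)\big).
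\end{equation*}
All terms are nonnegative, so the argument allows infinite expectations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1: construction of $w_k$.} Put $I_0=\{0\}$, $\ell_0=0$ and
\begin{equation*}
I_k=I_{k-1}\cup(I_{k-1}+\ell_{k-1}+g_k),\qquad\ell_k=2\ell_{k-1}+g_k .
\end{equation*}
Then $I_k$ has $2^k$ elements, $\max I_k=\ell_k$, and its two halves are at distance $g_k$. Also $\ell_m=2^m\sum_kg_k2^{-k}$.

Let $\mu_k$ be the law of $(Z_i)_{i\in I_k}$. By stationarity, each half has law $\mu_{k-1}$. Let $\rho_k$ be the positive part of $\mu_k-\mu_{k-1}\otimes\mu_{k-1}$. Then
\begin{equation}\label{rho}
\mu_k\le\mu_{k-1}\otimes\mu_{k-1}+\rho_k,\qquad\rho_k\le\mu_k,
\end{equation}
and the mass of $\rho_k$ is at most $\beta(g_k)$. The average of the $2^k$ one-dimensional marginals of $\rho_k$ is at most $P$. Let $w_k\in[0,1]$ be its density with respect to $P$. Then $E[w_k(Z_1)]\le\beta(g_k)$.

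\textbf{Step 2: induction over scales.} Let $\xi_k$ have the law of $r_{k1}\eta_{k1}f(Z_{k1})$. Define
\begin{equation*}
W_0=2\xi_0,\qquad W_k=W_{k-1}+W_{k-1}'+2^{k+1}\xi_k,
\end{equation*}
where the three terms are independent and $W'_{k-1}$ is a copy of $W_{k-1}$. Then $W_m$ has the law of $2V_n^*(f)$. Put $\Pi_k=\prod_{l=1}^k(1+\beta(g_l))$. We claim that
\begin{equation}\label{claim}
\sum_{i\in I_k}c_if(Z_i)\preceq\Pi_kW_k\qquad\text{for all }c\in[0,1]^{I_k}.
\end{equation}
For $k=0$ and normalized $\Phi$, (\ref{homog}) gives $E\Phi(c_0f(Z_0))\le\frac12E\Phi(2f(Z_0))\le E\Phi(2\xi_0)$.

Suppose (\ref{claim}) holds for $k-1$. Let $V$ and $U$ denote $\sum_{i\in I_k}c_if(z_i)$ when $z$ has law $\mu_k$ and $\mu_{k-1}\otimes\mu_{k-1}$, respectively. Both are centered. The two halves of $U$ are independent, so $U\preceq\Pi_{k-1}(W_{k-1}+W_{k-1}')$. For normalized $\Phi$, convexity and (\ref{homog}) give
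\begin{equation*}
\Phi\Big(\sum_{i\in I_k}c_if(z_i)\Big)\le2^{-k}\sum_{i\in I_k}\Phi\big(2^kf(z_i)\big).
\end{equation*}
Use the first inequality in (\ref{rho}), and apply this bound under $\rho_k$. We obtain
\begin{equation*}
E\Phi(V)\le E\Phi(U)+\int\Phi\big(2^kf(z)\big)\,w_k(z)\,dP(z).
\end{equation*}
Lemma \ref{key}, with $\nu$ the image of $w_k\,dP$ under $2^kf$, now yields
\begin{equation*}
V\preceq(1+\beta(g_k))(U+2^{k+1}\xi_k)\preceq(1+\beta(g_k))\,\Pi_{k-1}\big(W_{k-1}+W'_{k-1}+2^{k+1}\xi_k\big).
\end{equation*}
The right side is $\Pi_kW_k$, which proves (\ref{claim}).

\textbf{Step 3: averaging over shifts.} For each of the $n+\ell_m$ integers $s$ with $1-\ell_m\le s\le n$, let
\begin{equation*}
V^{(s)}=\sum_{i\in I_m}1\{1\le i+s\le n\}\,f(Z_{i+s}).
\end{equation*}
By stationarity and (\ref{claim}), $V^{(s)}\preceq\Pi_mW_m$. Each index in $\{1,\dots,n\}$ appears in exactly $2^m$ of these sums. So $V_n(f)$ is the average over $s$ of $aV^{(s)}$, where
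\begin{equation*}
a=\frac{n+\ell_m}{2^m}\le2+\sum_{k=1}^m\frac{g_k}{2^k}.
\end{equation*}
Convexity of $\Phi$ gives $V_n(f)\preceq a\Pi_mW_m\preceq C_gV_n^*(f)$.
\end{proof}

\subsection{Proofs for Section \ref{npiv}}

\begin{proof}[Proof of Theorem \ref{upper}]
Write $\tau=\sigma_{JK}^{-1}$ and $\Theta=\Theta(K)$. Assumption \ref{sieve} gives $\|S\|\lesssim1$, $\tau\gtrsim1$ and $\|A\|\lesssim\tau$. The rate condition therefore implies $K\Theta/n\to0$. Put
\begin{equation*}
u_i=Y_{1i}-Q_Jh_0(Y_{2i}),\qquad\zeta_i=b^K(X_i)u_i-E[b^Ku].
\end{equation*}
Since $AS'=I$, we have $AE[b^Ku]=0$. By Assumption \ref{bias}, $\tau\|E[b^Ku]\|\lesssim J^{-p/d}$.

\textbf{Step 1: the design matrices.} Apply Theorem \ref{matrix} to $f=\psi^Jb^{K\prime}-S$ and to $f=b^Kb^{K\prime}-G$. In both cases we may take $R$, $v^2$ and $D$ of order $K$. Thus
\begin{equation}\label{step1}
\Delta:=\|\widehat S-S\|+\|\widehat G-G\|=O_p\big(\sqrt{K\Theta/n}\big).
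\end{equation}

\textbf{Step 2: the score.} Let $\Lambda$ be a nonrandom matrix with $K$ columns, and let $f$ be the diagonal matrix with diagonal $\Lambda\zeta_i$. Then $\|f\|\le\|f\|_F\lesssim\|\Lambda\|\sqrt K$. Also $\|E[f^2]\|\le\|\Lambda\|^2\|E[u^2b^Kb^{K\prime}]\|\lesssim\|\Lambda\|^2$. Theorem \ref{matrix} with $D\asymp K$, together with $K\Theta\lesssim n$, gives
\begin{equation}\label{step2}
|\Lambda\,\mathbb E_n\zeta|_\infty=O_p\big(\|\Lambda\|\sqrt{\Theta/n}\big).
\end{equation}

\textbf{Step 3: the estimator.} We use the decomposition of \cite{CC18}. Note that $A=(G^{-1/2}S')^+G^{-1/2}$ and $\tau\Delta=O_p(K^{-1/2})=o_p(1)$. With probability approaching one, $\widehat G^{-1/2}\widehat S'$ therefore has full column rank and smallest singular value $\gtrsim\tau^{-1}$. On this event $\widehat A\widehat S'=I$, and Lemma \ref{cited}(iv) gives $\|\widehat A-A\|\lesssim\tau^2\Delta$. By (\ref{step1}) and the rate condition, $\sqrt J\|\widehat A-A\|=O_p(\tau)$. Moreover
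\begin{equation*}
\widehat h-Q_Jh_0=\psi^{J\prime}\big\{A\,\mathbb E_n\zeta+(\widehat A-A)(\mathbb E_n\zeta+E[b^Ku])\big\}.
\end{equation*}
By Assumption \ref{sieve}(iii),
\begin{equation*}
\|\widehat h-Q_Jh_0\|_\infty\lesssim\sqrt J\,|A\,\mathbb E_n\zeta|_\infty+\sqrt J\,\|\widehat A-A\|\big(\sqrt K\,|\mathbb E_n\zeta|_\infty+\|E[b^Ku]\|\big).
\end{equation*}
Using (\ref{step2}) with $\Lambda=A$ and $\Lambda=I$, this is $O_p(\tau\sqrt{K\Theta/n}+J^{-p/d})$. Assumption \ref{bias} completes the general bound.

In part (1), $J^{\varsigma/d}\sqrt{K\Theta/n}\asymp J^{-p/d}\asymp\delta_n$, and the rate condition holds because $J^{1/2-p/d}\lesssim1$. In part (2), $\tau\lesssim n^{1/4}$ and $K\Theta$ is at most a power of $\log n$.

For part (3), only Step 2 changes. Let $M_n=n^{1/(2+\delta)}$, fix $a\ge1$, and replace $\epsilon_i$ by $\epsilon_i1\{|\epsilon_i|\le aM_n\}$ in $\zeta_i$. The sample is unchanged outside an event of probability $\lesssim a^{-2-\delta}$. The centering changes by a vector of norm $\lesssim\sqrt KM_n^{-1-\delta}\lesssim n^{-1/2}$. For fixed $a$, Theorem \ref{matrix} applies with $v\asymp\|\Lambda\|$, $R\asymp\|\Lambda\|\sqrt KM_n$ and $D\asymp KM_n^2\lesssim n$. Here $\Theta(D)\asymp\Theta\asymp\log^2n$ and $KM_n^2\Theta\lesssim n$. Since $a$ is arbitrary, (\ref{step2}) follows.
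\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Choose $j$ with $2^{-jp}\asymp\delta_n$ and put $J=2^{jd}$. Then $n2^{-j(2(p+\varsigma)+d)}\asymp\Theta(J)$. Take $M$ distinct dyadic cubes of side $2^{-j}$, with $M=3$ in case (a) and $M=\lceil\sqrt J\rceil$ in case (b). Let $\mathcal E$ be the event that $X$ lies in their union. Its probability is $\omega\asymp M/J$. Let $q$ be the largest integer with $\bar\beta(q)\ge2\omega$. Then $q\asymp J^{1/\gamma}$ in case (a) and $q\asymp\log J$ in case (b). In both cases $q\log M\asymp\Theta(J)$, and $q\le n$ for large $n$.

Fix a small $a\in(0,1]$ with $a\|h\|_\infty\le1$ for all $h\in B(p,L)$. For each of the $M$ cubes, define $P_\Omega$ as follows. Draw $(X,Y_2)\sim F$, and then draw $Y_1\in\{-1,1\}$ with conditional mean $aTh_\Omega(X)$. Under $P_\Omega$, model (\ref{model}) holds with $h_0=ah_\Omega$ and $|\epsilon|\le2$. Define $P_0$ in the same way with $h_0=0$.

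Apply Lemma \ref{sticky} to each of these laws, with the same $\mathcal E$ and $q$. The resulting processes have $\beta(t)\le2\omega1\{t<q\}\le\bar\beta(t)$, so they belong to $\mathcal P$. The sample is a fixed function of $n+q-1\le2n$ independent draws from the associated law $\lambda_\Omega$ or $\lambda_0$.

The laws $\lambda_\Omega$ and $\lambda_0$ differ only in the conditional law of $Y_1$ on $\mathcal E$. On $\mathcal E$ they are $\alpha/\omega\le2/q$ times $P_\Omega$ and $P_0$. A sign with mean $x$ has Kullback--Leibler divergence at most $x^2$ from a symmetric sign. The divergence between the sample laws is thus at most
\begin{equation*}
2n\cdot\frac2q\cdot a^2E[(Th_\Omega(X))^2]\lesssim\frac{a^2n\,2^{-j(2(p+\varsigma)+d)}}q\lesssim a^2\log M .
\end{equation*}
By Fano's inequality, any rule for identifying $\Omega$ has maximal error probability at least $1-Ca^2-\log2/\log3$. This exceeds $1/4$ for small $a$. The functions $ah_\Omega$ have disjoint supports, so their pairwise distances are $\gtrsim a\delta_n$. The result follows.
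\end{proof}

\begin{proof}[Proof of Lemma \ref{design}]
Let $X$ be uniform on $[0,1]^d$. Let $\varrho$ be independent of $X$, with $\mathbb P(\varrho=l)=a_l:=(1-2^{-\varsigma})2^{-l\varsigma}$ for $l\ge0$. Given $(X,\varrho)$, let $Y_2$ be uniform on the dyadic cube of side $2^{-\varrho}$ that contains $X$. Then $Y_2$ is uniform and $T=\sum_la_l\mathsf E_l$, where $\mathsf E_l$ averages over the cubes of side $2^{-l}$. The operator $T$ is positive definite and commutes with each $\mathsf E_j$.

On the range of $\mathsf E_j$, the eigenvalues of $T$ are at least $\sum_{l\ge j}a_l=2^{-j\varsigma}$. On the kernel of $\mathsf E_j$, $T$ acts separately on each cube of side $2^{-j}$, as a rescaled copy of $2^{-j\varsigma}T$. Assumption \ref{link} follows by taking $h_\Omega$ to be $2^{-jp}$ times a rescaled smooth bump with integral zero.

Let $\psi^J=b^K$ be a cube-by-cube orthonormal basis of the space $\Psi$ of piecewise polynomials of degree $\lfloor p\rfloor$ at level $j$. Assumption \ref{sieve} holds. Let $\Pi$ be the orthogonal projection onto $\Psi$. It commutes with $\mathsf E_j$, is bounded in sup norm, and satisfies $\|h-\Pi h\|_\infty\lesssim2^{-jp}$ on $B(p,L)$.

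The matrix $S$ represents $\Pi T$ on $\Psi$. On $\Psi\cap\ker\mathsf E_j$ it is block diagonal, and each block is $2^{-j\varsigma}$ times one fixed positive definite matrix. Its inverse there has norm $\lesssim2^{j\varsigma}$, both in $L^2$ and in sup norm. Together with the bound on the range of $\mathsf E_j$, this gives $\sigma_{JK}^{-1}\lesssim2^{j\varsigma}\asymp J^{\varsigma/d}$.

Finally, $Q_Jh-\Pi h=(\Pi T|_\Psi)^{-1}\Pi T(h-\Pi h)$. Since $h-\Pi h\in\ker\mathsf E_j$, the function $\Pi T(h-\Pi h)$ lies in $\Psi\cap\ker\mathsf E_j$ and has sup norm $\lesssim2^{-j(p+\varsigma)}$. Hence $\|h-Q_Jh\|_\infty\lesssim2^{-jp}$. The second term in Assumption \ref{bias} is zero because $J=K$.
\end{proof}

\subsection{Proofs for Section \ref{ls}}

\begin{proof}[Proof of Corollary \ref{lscor}]
Smooth bumps satisfy Assumption \ref{link} with $\varsigma=0$, so Theorem \ref{lower} gives the lower bound.

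For the upper bound, use the piecewise polynomial basis above. Assumption \ref{sieve} holds. The operator $Q_J$ is the $L^2(X)$ projection, computed cube by cube. Hence $\|h_0-Q_Jh_0\|_\infty\lesssim K^{-p/d}$ and $E[b^Ku]=0$. Since $K\Theta(K)/n\asymp\delta_n^2\to0$, (\ref{step1}) and (\ref{step2}) hold. The matrix $\widehat G$ is block diagonal with blocks of fixed size, and $\|\widehat G-G\|=o_p(1)$. So the norm of $\widehat G^{-1}$ as an operator on $\ell^\infty$ is $O_p(1)$. Therefore
\begin{equation*}
\|\widehat h-Q_Jh_0\|_\infty\lesssim\sqrt K\,|\widehat G^{-1}\mathbb E_n\zeta|_\infty=O_p\big(\sqrt{K\Theta(K)/n}\big)=O_p(\delta_n).
\end{equation*}
This gives the upper bound.
\end{proof}

\subsection{Proofs for Section \ref{useful}}

\begin{proof}[Proof of Theorem \ref{matrix}]
In case (a), let $\vartheta=(\gamma-1)/(2\gamma)$ and let $k^*\ge0$ be the least integer with $2^{k^*}\ge D^{1/\gamma}$. In case (b), let $\vartheta=1/2$ and let $k^*\ge0$ be the least integer with $2^{k^*}\ge\gamma^{-1}\log(eD)$. Take
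\begin{equation*}
g_k=\big\lceil2^{k/2}+2^{k-\vartheta|k-k^*|}\big\rceil .
\end{equation*}
Then $\sum_kg_k2^{-k}\lesssim1$ and $\sum_k\beta(g_k)\lesssim1$, so $C_g\lesssim1$. By Theorem \ref{main},
\begin{equation*}
E\|V_n(f)\|\lesssim\sum_{k=0}^m2^kE\|U_k(f)\|.
\end{equation*}

Put $n_k=2^{m-k}\le n2^{-k}$, $x_0=D$ and $x_k=D\beta(g_k)$ for $k\geq1$. The matrices $E[U_kU_k']$ and $E[U_k'U_k]$ have norm at most $n_kv^2$ and trace at most $n_kv^2x_k$. The trace bound gives
\begin{equation}\label{high}
2^kE\|U_k\|\le v\sqrt{n2^kx_k}.
\end{equation}
Next apply Lemma \ref{cited}(i) with $\Gamma_2=E[U_k'U_k]$ and $\Gamma_1=E[U_kU_k']+n_kv^2ee'$, where $e$ is a unit vector. Then $n_kv^2\le s^2\le2n_kv^2$ and $\bar d\le1+2x_k$. So
\begin{equation}\label{low}
2^kE\|U_k\|\lesssim v\sqrt{n2^k\log(2+x_k)}+R\,2^k\log(2+x_k).
\end{equation}
We use (\ref{high}) for $k>k^*$ and (\ref{low}) for $k\le k^*$.

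In case (a), $2^{k^*}\asymp\Theta(D)$. For $l\ge1$ we have $x_{k^*+l}\lesssim2^{-(\gamma+1)l/2}$, so (\ref{high}) is $\lesssim v\sqrt{n\Theta(D)}\,2^{-(\gamma-1)l/4}$. For $0\le l\le k^*$ we have $x_{k^*-l}\lesssim2^{2\gamma l}$, so (\ref{low}) is
\begin{equation*}
\lesssim v\sqrt{n\Theta(D)(1+l)2^{-l}}+R\,\Theta(D)(1+l)2^{-l}.
\end{equation*}
Both bounds are summable in $l$.

In case (b), $2^{k^*}\asymp\log(eD)$. For $l\ge1$ we have $x_{k^*+l}\le c_0D(eD)^{-2^{l/2}}\le c_0\exp(-2^{l/2})$, so the terms (\ref{high}) sum to $\lesssim v\sqrt{n\log(eD)}$. For $k\le k^*$ we have $x_k\le D$, so the terms (\ref{low}) sum to $\lesssim v\sqrt{n\Theta(D)}+R\,\Theta(D)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bern}]
(1) Split the sample into $\lfloor n/q\rfloor$ blocks of length $q$ and a remainder. The remainder contributes at most $qR$ to $|V_n(f)|$, hence at most a factor $e^{1/12}$ to the left side. If there is no complete block, this proves the claim.

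The blocks form a stationary sequence with mixing coefficients
\begin{equation*}
\beta'(t)\le\beta((t-1)q+1)\le\exp(-2(t-1)\log n).
\end{equation*}
Apply Theorem \ref{main} to this sequence with $g_k=1+\lceil2^k/\log n\rceil$. Then $\beta'(g_k)\le n^{-1}e^{-2^k}$ and $\sum_kg_k2^{-k}\le2+1/\log2$. It follows that $\prod_k(1+\beta'(g_k))\le1.09$ and $C_g\le12$.

The left side of (1) is thus at most $e^{1/12}E\exp(\theta|V^*|)$, where $V^*$ is the independent sum for the blocks. It satisfies
\begin{equation*}
\theta|V^*|\le\theta|U_0|+\sum_{k\ge1}\sum_j2^k\eta_{kj}.
\end{equation*}
The terms on the right are independent. There are fewer than $n$ pairs $(k,j)$ with $k\ge1$, and each has $E\exp(2^k\eta_{kj})\le1+1/n$. Together they contribute a factor of at most $e$. Finally, $U_0\preceq U$ and $e^{13/12}<3$.

(2) The summands of $U$ have norm at most $qR$, and their variance parameter is at most $nv_q^2$. For $\theta\le1/(qR)$, Lemma \ref{cited}(ii) gives $Ee^{\theta\|U\|}\le(d_1+d_2)\exp(\frac34\theta^2nv_q^2)$. By part (1) and Markov's inequality, the probability is at most
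\begin{equation*}
3(d_1+d_2)\exp\big(-\theta x+\tfrac34\theta^2nv_q^2\big).
\end{equation*}
Take $\theta=x/(\frac32nv_q^2+qRx)$.

(3) Part (1) extends to $\|\cdot\|_{\mathcal F}$ by monotone convergence. We have $e^y-1-y\le\frac34y^2$ on $[0,1]$. For $\theta\le1/(qR)$, Lemma \ref{cited}(iii) therefore gives
\begin{equation*}
\log Ee^{\theta\|U\|_{\mathcal F}}\le\tfrac52\theta E\|U\|_{\mathcal F}+\tfrac34\theta^2nv_q^2 .
\end{equation*}
Conclude as in (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{donsker}]
Let $g_k$ be the least $t\ge1$ with $\beta(t)\le t4^{-k}$. Since $\beta(t)/t$ is nonincreasing, $g_k=1+\#\{t:2^{-k}<\sqrt{\beta(t)/t}\}$. Hence
\begin{equation}\label{gaps}
\sum_{k\ge1}2^k\beta(g_k)\le\sum_{k\ge1}g_k2^{-k}\le1+2\Sigma,
\end{equation}
and $C_g$ is bounded in terms of $\Sigma$.

Let $\mathcal H$ be any countable class of centered functions. Condition on the $Z_{kj}$ and $\eta_{kj}$, and replace the signs by standard normal variables, at the cost of a factor $\sqrt{\pi/2}$. The definition of $\mathcal G$ and Jensen's inequality give, for any $k_0\ge0$,
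\begin{equation}\label{tail}
E\Big\|\sum_{k\ge k_0}2^kU_k\Big\|_{\mathcal H}\le\sqrt{\pi/2}\;\mathcal G(\mathcal H)\Big(n\sum_{k\ge k_0}2^kE[w_k(Z_1)]\Big)^{1/2}.
\end{equation}

(1) Taking a single point $z_1$ shows that all $f\in\mathcal F$ are bounded by $\sqrt{\pi/2}\,\mathcal G(\mathcal F)$. So $\mathcal H=\{f-Pf:f\in\mathcal F\}$ has $\mathcal G(\mathcal H)\le2\mathcal G(\mathcal F)$. Combine Remark \ref{classes}, (\ref{gaps}) and (\ref{tail}) with $k_0=0$.

(2) Let $\mathcal H_\delta$ consist of the centered differences $f-g-P(f-g)$, with $f,g\in\mathcal F$, whose variance under $P$ is at most $\delta^2$. Then $\mathcal G(\mathcal H_\delta)\le4\mathcal G(\mathcal F)$. Because $\mathcal F$ is Donsker for $P$, it is totally bounded in the variance semimetric. Moreover the i.i.d.\ empirical process satisfies
\begin{equation*}
\lim_{\delta\to0}\limsup_{n\to\infty}E\|\nu_n^{\rm iid}\|_{\mathcal H_\delta}=0
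\end{equation*}
\citep[Section 2.3]{VW}. The contraction principle removes the $\eta_{kj}$, and desymmetrization removes the signs. So $n^{-1/2}E\|U_k\|_{\mathcal H_\delta}$ has the same property for each fixed $k$. By Remark \ref{classes} and (\ref{tail}), for every $k_0\ge1$,
\begin{equation*}
\lim_{\delta\to0}\limsup_{n\to\infty}E\|\nu_n\|_{\mathcal H_\delta}\lesssim\mathcal G(\mathcal F)\Big(\sum_{k\ge k_0}2^k\beta(g_k)\Big)^{1/2}.
\end{equation*}
The right side tends to zero as $k_0\to\infty$, by (\ref{gaps}). This proves asymptotic equicontinuity.

Monotonicity gives $t\sqrt{\beta(t)/t}\le\Sigma$, so $\sum_t\beta(t)\le\Sigma^2$. The finite-dimensional distributions then converge by the central limit theorem for bounded sequences with summable mixing coefficients \citep{Ibragimov}.
\end{proof}

\section{Supplementary lemmas and their proofs}

\begin{lemma}\label{sticky}
Let $P$ be a law, let $\mathcal E$ be a set with $\omega=P(\mathcal E)\in(0,1/2]$, and let $q\ge1$. Define $\alpha$ by $1-(1-\alpha)^q=\omega$, and let $\{Z_i^*\}$ be i.i.d.\ with law
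\begin{equation*}
\lambda=\alpha P(\cdot|\mathcal E)+(1-\alpha)P(\cdot|\mathcal E^c).
\end{equation*}
Let $Z_i=Z_s^*$, where $s$ is the largest index in $(i-q,i]$ with $Z_s^*\in\mathcal E$, and $s=i$ if there is none. Then $\{Z_i\}$ is strictly stationary with marginal $P$, $\beta(t)\le2\omega1\{t<q\}$, and $\alpha\le2\omega/q$.
\end{lemma}

\begin{proof}
Stationarity is clear. The event $Z_i\in\mathcal E$ has probability $1-(1-\alpha)^q=\omega$. Given this event $Z_i$ has law $P(\cdot|\mathcal E)$, and otherwise it has law $P(\cdot|\mathcal E^c)$. Also $\alpha\le-q^{-1}\log(1-\omega)\le2\omega/q$.

The past $(Z_i)_{i\le0}$ is a function of $(Z_s^*)_{s\le0}$, and $(Z_i)_{i\ge q}$ is a function of $(Z_s^*)_{s\ge1}$. So $\beta(t)=0$ for $t\ge q$. For $i\ge1$, define $\widetilde Z_i$ by the same rule using only indices $s\ge1$. The sequence $(\widetilde Z_i)_{i\ge1}$ is independent of the past, and it equals $(Z_i)_{i\ge1}$ with probability at least $1-\omega$. The triangle inequality for total variation gives $\beta(1)\le2\omega$.
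\end{proof}

The last lemma records the published inequalities used above.

\begin{lemma}\label{cited}
In (i) and (ii), let $U$ be a sum of independent centered $d_1\times d_2$ matrices, each of norm at most $b$. Let $\Gamma_1-E[UU']$ and $\Gamma_2-E[U'U]$ be positive semidefinite. Put $s^2=\max\{\|\Gamma_1\|,\|\Gamma_2\|\}$ and $\bar d=(\mathrm{tr}\,\Gamma_1+\mathrm{tr}\,\Gamma_2)/s^2$.
\begin{enumerate}[(i)]
\item (\citealp{Minsker}; \citealp[Section 7.3]{Tropp}.) For a universal constant $C$,
\begin{equation*}
E\|U\|\le C\Big(s\sqrt{\log(1+\bar d)}+b\log(1+\bar d)\Big).
\end{equation*}
\item (\citealp[Section 6.6]{Tropp}, applied to the Hermitian dilation.) For $0\le\theta<3/b$,
\begin{equation*}
Ee^{\theta\|U\|}\le(d_1+d_2)\exp\Big(\frac{\theta^2s^2/2}{1-\theta b/3}\Big).
\end{equation*}
\item \citep{Bousquet}. Let $W$ be the supremum of the absolute value of an i.i.d.\ sum over a countable class of centered functions bounded by $b$. Suppose each sum has variance at most $s^2$. For $\theta\ge0$,
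\begin{equation*}
\log Ee^{\theta(W-EW)}\le b^{-2}(s^2+2bEW)(e^{\theta b}-1-\theta b).
\end{equation*}
\item \citep{Wedin}. If the matrices $M_1$ and $M_2$ have the same size and rank, then
\begin{equation*}
\|M_1^+-M_2^+\|\le2\|M_1^+\|\,\|M_2^+\|\,\|M_1-M_2\|.
\end{equation*}
\end{enumerate}
\end{lemma}

{\small
\begin{thebibliography}{99}

\bibitem[Adamczak(2008)]{Adamczak} \textsc{Adamczak, R.} (2008): ``A Tail Inequality for Suprema of Unbounded Empirical Processes with Applications to Markov Chains,'' \emph{Electronic Journal of Probability}, 13, 1000--1034.

\bibitem[Arcones and Yu(1994)]{AY} \textsc{Arcones, M. A. and B. Yu} (1994): ``Central Limit Theorems for Empirical and U-Processes of Stationary Mixing Sequences,'' \emph{Journal of Theoretical Probability}, 7, 47--71.

\bibitem[Banna et~al.(2016)]{BMY} \textsc{Banna, M., F. Merlev\`ede, and P. Youssef} (2016): ``Bernstein-Type Inequality for a Class of Dependent Random Matrices,'' \emph{Random Matrices: Theory and Applications}, 5, 1650006.

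\bibitem[Berbee(1979)]{Berbee} \textsc{Berbee, H. C. P.} (1979): \emph{Random Walks with Stationary Increments and Renewal Theory}, Mathematisch Centrum, Amsterdam.

\bibitem[Blundell et~al.(2007)]{BCK} \textsc{Blundell, R., X. Chen, and D. Kristensen} (2007): ``Semi-Nonparametric IV Estimation of Shape-Invariant Engel Curves,'' \emph{Econometrica}, 75, 1613--1669.

\bibitem[Bousquet(2002)]{Bousquet} \textsc{Bousquet, O.} (2002): ``A Bennett Concentration Inequality and Its Application to Suprema of Empirical Processes,'' \emph{Comptes Rendus Math\'ematique}, 334, 495--500.

\bibitem[Chen and Christensen(2013)]{CC13} \textsc{Chen, X. and T. M. Christensen} (2013): ``Optimal Uniform Convergence Rates for Sieve Nonparametric Instrumental Variables Regression,'' arXiv:1311.0412.

\bibitem[Chen and Christensen(2015)]{CC15} \textsc{Chen, X. and T. M. Christensen} (2015): ``Optimal Uniform Convergence Rates and Asymptotic Normality for Series Estimators under Weak Dependence and Weak Conditions,'' \emph{Journal of Econometrics}, 188, 447--465.

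\bibitem[Chen and Christensen(2018)]{CC18} \textsc{Chen, X. and T. M. Christensen} (2018): ``Optimal Sup-Norm Rates and Uniform Inference on Nonlinear Functionals of Nonparametric IV Regression,'' \emph{Quantitative Economics}, 9, 39--84.

\bibitem[Chen et~al.(2025)]{CCK} \textsc{Chen, X., T. Christensen, and S. Kankanala} (2025): ``Adaptive Estimation and Uniform Confidence Bands for Nonparametric Structural Functions and Elasticities,'' \emph{Review of Economic Studies}, 92, 162--196.

\bibitem[Chen and Reiss(2011)]{CR} \textsc{Chen, X. and M. Reiss} (2011): ``On Rate Optimality for Ill-Posed Inverse Problems in Econometrics,'' \emph{Econometric Theory}, 27, 497--521.

\bibitem[Deb and Mukherjee(2024)]{DM} \textsc{Deb, N. and D. Mukherjee} (2024): ``Trade-off Between Dependence and Complexity for Nonparametric Learning: An Empirical Process Approach,'' arXiv preprint.

\bibitem[Doukhan et~al.(1994)]{DMR94} \textsc{Doukhan, P., P. Massart, and E. Rio} (1994): ``The Functional Central Limit Theorem for Strongly Mixing Processes,'' \emph{Annales de l'Institut Henri Poincar\'e (B)}, 30, 63--82.

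\bibitem[Doukhan et~al.(1995)]{DMR95} \textsc{Doukhan, P., P. Massart, and E. Rio} (1995): ``Invariance Principles for Absolutely Regular Empirical Processes,'' \emph{Annales de l'Institut Henri Poincar\'e (B)}, 31, 393--427.

\bibitem[Gin\'e and Zinn(1991)]{GZ} \textsc{Gin\'e, E. and J. Zinn} (1991): ``Gaussian Characterization of Uniform Donsker Classes of Functions,'' \emph{The Annals of Probability}, 19, 758--782.

\bibitem[Hall and Horowitz(2005)]{HH} \textsc{Hall, P. and J. L. Horowitz} (2005): ``Nonparametric Methods for Inference in the Presence of Instrumental Variables,'' \emph{The Annals of Statistics}, 33, 2904--2929.

\bibitem[Hansen(2008)]{Hansen} \textsc{Hansen, B. E.} (2008): ``Uniform Convergence Rates for Kernel Estimation with Dependent Data,'' \emph{Econometric Theory}, 24, 726--748.

\bibitem[Hoeffding(1963)]{Hoeffding} \textsc{Hoeffding, W.} (1963): ``Probability Inequalities for Sums of Bounded Random Variables,'' \emph{Journal of the American Statistical Association}, 58, 13--30.

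\bibitem[Ibragimov(1962)]{Ibragimov} \textsc{Ibragimov, I. A.} (1962): ``Some Limit Theorems for Stationary Processes,'' \emph{Theory of Probability and Its Appl, 7, 349--382.}

\bibitem[Masry(1996)]{Masry} \textsc{Masry, E.} (1996): ``Multivariate Local Polynomial Regression for Time Series: Uniform Strong Consistency and Rates,'' \emph{Journal of Time Series Analysis}, 17, 571--599.

\bibitem[Merlev\`ede et~al.(2009)]{MPR} \textsc{Merlev\`ede, F., M. Peligrad, and E. Rio} (2009): ``Bernstein Inequality and Moderate Deviations under Strong Mixing Conditions,'' in \emph{High Dimensional Probability V}, IMS, 273--292.

\bibitem[Minsker(2017)]{Minsker} \textsc{Minsker, S.} (2017): ``On Some Extensions of Bernstein's Inequality for Self-Adjoint Operators,'' \emph{Statistics \& Probability Letters}, 127, 111--119.

\bibitem[Newey and Powell(2003)]{NP} \textsc{Newey, W. K. and J. L. Powell} (2003): ``Instrumental Variable Estimation of Nonparametric Models,'' \emph{Econometrica}, 71, 1565--1578.

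\bibitem[Rio(1998)]{Rio} \textsc{Rio, E.} (1998): ``Processus empiriques absolument r\'eguliers et entropie universelle,'' \emph{Probability Theory and Related Fields}, 111, 585--608.

\bibitem[Samson(2000)]{Samson} \textsc{Samson, P.-M.} (2000): ``Concentration of Measure Inequalities for Markov Chains and $\Phi$-Mixing Processes,'' \emph{The Annals of Probability}, 28, 416--461.

\bibitem[Shao(2000)]{Shao} \textsc{Shao, Q.-M.} (2000): ``A Comparison Theorem on Moment Inequalities between Negatively Associated and Independent Random Variables,'' \emph{Journal of Theoretical Probability}, 13, 343--356.

\bibitem[Stone(1982)]{Stone} \textsc{Stone, C. J.} (1982): ``Optimal Global Rates of Convergence for Nonparametric Regression,'' \emph{The Annals of Statistics}, 10, 1040--1053.

\bibitem[Tropp(2015)]{Tropp} \textsc{Tropp, J. A.} (2015): ``An Introduction to Matrix Concentration Inequalities,'' \emph{Foundations and Trends in Machine Learning}, 8, 1--230.

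\bibitem[van der Vaart and Wellner(1996)]{VW} \textsc{van der Vaart, A. W. and J. A. Wellner} (1996): \emph{Weak Convergence and Empirical Processes}, Springer, New York.

\bibitem[Viennet(1997)]{Viennet} \textsc{Viennet, G.} (1997): ``Inequalities for Absolutely Regular Sequences: Application to Density Estimation,'' \emph{Probability Theory and Related Fields}, 107, 467--492.

\bibitem[Wedin(1973)]{Wedin} \textsc{Wedin, P.-\AA.} (1973): ``Perturbation Theory for Pseudo-Inverses,'' \emph{BIT}, 13, 217--232.

\bibitem[Yu(1994)]{Yu} \textsc{Yu, B.} (1994): ``Rates of Convergence for Empirical Processes of Stationary Mixing Sequences,'' \emph{The Annals of Probability}, 22, 94--116.

\end{thebibliography}
}

\end{document}
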